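# Singularities in Calogero–Moser varieties of Weyl groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the singularities of the Calogero–Moser varieties of all Weyl groups, at every nowhere vanishing parameter. We list the symplectic leaves, determine their closure order and identify the transverse slices. The local models are Coulomb branches of prehomogeneous vector spaces. In types $G_2,F_4,E_8$ at equal parameters, the deepest singularity is the Coulomb branch of the space parameterizing cubic, quartic and quintic rings respectively. We deduce that the fake degrees of the cuspidal families of these groups enumerate such rings.

## 1. Introduction

Etingof and Ginzburg [EG] attach to a finite reflection group $W\subset GL(\mathfrak t)$ a family of Calogero–Moser varieties $\mathcal Z_c(W)$ deforming $(\mathfrak t\oplus\mathfrak t^*)/W$. They are the spectra of the centres of the rational Cherednik algebras $\mathbf H_c$ at $t=0$. They have symplectic singularities, and for Weyl groups their geometry is expected to reflect the unipotent characters of finite groups of Lie type [Bo].

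Bellamy, Maksimau and Schedler [BMS] determined these singularities for wreath products, using quiver varieties. Among Weyl groups this covers types $A$ and $B$. No quiver description is known for the exceptional groups. Type $G_2$ was studied through explicit equations [BBFJLS], the Calogero–Moser families of $F_4$ were found by computer [BoT], and [Ci] gives partial results on families in type $E$. To our knowledge, the deepest singularities in types $F_4$ and $E$ had not been identified.

In this article $W$ is the Weyl group of an adjoint simple group $G$, with Cartan subalgebra $\mathfrak t$ and root system $R$. We assume that the parameter $c\colon R\to\mathbb C$ vanishes nowhere. Otherwise $\mathcal Z_c(W)=\mathcal Z_c(W')/(W/W')$, where $W'$ is generated by the reflections with $c\ne0$. We call the parameters *equal* if $c^2$ is constant, and then normalize $c=1$. Isomorphisms of germs are formal, and Poisson up to a scalar.

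For $\lambda\in\mathfrak t$, put
$$R_0=\{\alpha\mid\alpha(\lambda)=0\},\qquad R_1=\{\alpha\mid\alpha(\lambda)=c_\alpha\}.$$
In Section 2 we attach to these sets an explicit affine variety $\mathcal M_\lambda$. When $c=1$, it is the Coulomb branch $\mathcal M(V)$, in the sense of [BFN], of the Levi subgroup $L=Z_G(\lambda)$ acting on the prehomogeneous space $V=\bigoplus_{\alpha\in R_1}\mathfrak g_\alpha$.

**Theorem 1.1.** *Every germ of $\mathcal Z_c(W)$ is isomorphic to a germ of some $\mathcal M_\lambda$.*

### 1.1. Transverse slices

A *cuspidal point* is a zero-dimensional leaf. Every transverse slice is the germ at a cuspidal point for a parabolic subgroup, so the following theorem describes all singularities. Let $\mathcal O(j,N)$ be the set of $N\times N$ matrices of rank $j$ and square zero.

**Theorem 1.2.** *The variety $\mathcal Z_c(W)$ has a cuspidal point exactly in the following cases. The point is unique, and its germ $S(W)$ is the germ at the vertex of the cone listed.*

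| $W$ | parameters | $S(W)$ |
|---|---|---|
| $B_{j(j+m)}$, $j,m\ge1$ | $c_{\rm short}=\pm m\,c_{\rm long}$ | $\overline{\mathcal O(j,2j+m)}$ |
| $D_{j^2}$, $j\ge2$ | | the double cover of $\overline{\mathcal O(j,2j)}$ |
| $G_2$ | unequal | $\mathbb C^4/\pm1$ |
| $G_2$ | equal | $\mathcal M(S^3\mathbb C^2)$ |
| $F_4$ | unequal | the isolated singularity $\mathcal M_\lambda$ of Section 4(d) |
| $F_4$ | equal | $\mathcal M(\mathbb C^2\otimes S^2\mathbb C^3)$ |
| $E_6$ | | $S(E_6)\times\mathbb C^2\cong\mathcal M(\mathbb C^2\otimes\mathbb C^3\otimes\mathbb C^3\oplus\mathbb C^3)$ |
| $E_7$ | | $\mathbb C^{14}/\pm1$ |
| $E_8$ | | $\mathcal M(\mathbb C^4\otimes\wedge^2\mathbb C^5)$ |

The four spaces $V$ in the table come from the nilpotent orbits $G_2(a_1)$, $F_4(a_3)$, $E_7(a_5)$ and $E_8(a_7)$. The Hilbert series of their Coulomb branches are given by (2.1). The first row is due to [BMS], and the second follows from it and [BeT]. The third row was known for generic parameters [BBFJLS].

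### 1.2. Symplectic leaves

**Theorem 1.3.** *The leaves $\mathfrak L_P$ of $\mathcal Z_c(W)$ correspond bijectively to the conjugacy classes of parabolic subgroups $P$ that are trivial or appear in the table with parameter $c|_P$. The slice to $\mathfrak L_P$ is $S(P)$. If $0<\operatorname{rk}Q<\operatorname{rk}P$, then $\mathfrak L_P\subset\overline{\mathfrak L_Q}$, except precisely when one of $P,Q$ is $E_7$, or $P=F_4$ with unequal parameters.*

### 1.3. Rings of small rank

Let $(n,W,b)$ be $(3,G_2,1)$, $(4,F_4,4)$ or $(5,E_8,16)$, with $c=1$. By the work of Delone–Faddeev and Bhargava [Bh], the space $V$ parameterizes rings of rank $n$, equipped with a resolvent when $n>3$.

A permutation $\gamma\in\mathfrak S_n$ with cycle lengths $n_i$ defines the étale $\mathbb C((t))$-algebra $E_\gamma=\prod_i\mathbb C((t^{1/n_i}))$. Its automorphism group is the centralizer $Z(\gamma)$. Let $X_{\gamma,d}$ be the projective variety of $\mathbb C[[t]]$-orders in $E_\gamma$, with resolvent, whose discriminant has valuation $d$. For $\rho\in\operatorname{Irr}Z(\gamma)$, put
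$$\zeta_{\gamma,\rho}(z)=\sum_{d,i}(-1)^i\,[H^i(X_{\gamma,d}):\rho]\,z^d.$$
Write $f_\chi$ for the fake degree of $\chi\in\operatorname{Irr}W$, and $D(z)=\prod(1-z^{d_i})$, where the $d_i$ are the degrees of $W$.

**Theorem 1.4.** *The conjugacy classes of pairs $(\gamma,\rho)$ with $\zeta_{\gamma,\rho}\ne0$ number $4$, $11$ and $17$ respectively. There is a bijection $(\gamma,\rho)\mapsto\chi$ from these onto the Calogero–Moser family of the cuspidal point, such that*
$$f_\chi(z)=z^b\,D(z)\,\zeta_{\gamma,\rho}(z).$$

This family is Lusztig's cuspidal family. Thus the groups $\mathfrak S_3,\mathfrak S_4,\mathfrak S_5$, and the pairs $(\gamma,\rho)$ that Lusztig uses to label unipotent characters, arise from the singularity. We do not prove that our labelling coincides with his.

### 1.4. Method of proof

The trigonometric Calogero–Moser variety maps to both $T^\vee/W$ and $\mathfrak t/W$. Localizing over the first gives the varieties $\mathcal Z_c$, and localizing over the second gives the varieties $\mathcal M_\lambda$. The relation between Cherednik algebras and Coulomb branches with adjoint matter is known [Va, BFN, GKO], as is the localization of Coulomb branches [BFN, We]. We give a direct treatment, following the ideas of [GKV, BFM, Te], in order to allow unequal parameters.

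The main problem is to decide which germ is which. We do this by inducing discrete series from graded Hecke algebras. The induced modules are orthonormal for an Euler form, which forces many simple modules to lie at the vertex of $\mathcal M_\lambda$. Verma modules are orthonormal too, and comparing the two systems gives Theorem 1.4.

### 1.5. Outline of the article

Section 2 introduces Coulomb branches, and Section 3 relates them to Calogero–Moser varieties. Section 4 shows that five of the local models are cones. Section 5 treats discrete series. Theorems 1.2 and 1.3 are proved in Section 6, and Theorem 1.4 in Section 7.

## 2. Coulomb branches

### 2.1. Definition

Let $r=\dim\mathfrak t$, let $\Lambda\subset\mathfrak t$ be the coweight lattice, and fix a rational $W$-invariant inner product. Everything below applies factor by factor to semisimple adjoint groups. Put $K=\bigoplus_{m\in\Lambda}\mathbb C(\mathfrak t)\tau^m$, with Poisson bracket $\{g,\tau^m\}=(\partial_mg)\tau^m$.

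A *datum* $(R_0,\Xi)$ consists of a parabolic subsystem $R_0\subset R$, with Weyl group $W_0$, and a finite $W_0$-stable set $\Xi$ of affine functions $\xi$ with linear parts $\bar\xi\in R$. We require the hyperplanes $\xi=0$ to be distinct from one another and from the root hyperplanes of $R_0$.

Let $\mathcal A(R_0,\Xi)$ be the ring of all $f=\sum f_m\tau^m\in K^{W_0}$ such that:

1. the $f_m$ have poles only along root hyperplanes of $R_0$;
2. for $\alpha\in R_0$, we have $f\in B_\alpha:=\mathbb C[\mathfrak t]_{(\alpha)}[\Lambda][(\tau^{\alpha^\vee}-1)/\alpha]$;
3. for $\xi\in\Xi$, each $f_m$ vanishes along $\xi=0$ to order at least $-\bar\xi(m)$.

Define $\mathcal M_\lambda=\operatorname{Spec}\mathcal A(R_0,R_1)$, and put
$$\kappa_m=\prod_{\xi\in\Xi}\xi^{\max(0,-\bar\xi(m))}\Big/\prod_{\alpha\in R_0}\alpha^{\max(0,-\alpha(m))}.$$

**Lemma 2.1.** *If $m$ has maximal norm in the support of $f\in\mathcal A(R_0,\Xi)$, then $f_m=\kappa_mg$, where $g$ is a polynomial invariant under the stabilizer $W_{0,m}$.*

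*Proof.* We need only bound the pole along $\alpha=0$. Put $u=\tau^{\alpha^\vee}$, and write the part of $f$ supported on $m+\mathbb Z\alpha^\vee$ as $\tau^mh(u)$. This part lies in $B_\alpha$, and its support lies between $m$ and $s_\alpha m$. If the coefficients of $h$ have maximal pole order $p>0$, then $\alpha^ph\in(\alpha,u-1)^p$. So $\alpha^ph$ reduces modulo $\alpha$ to a nonzero multiple of $(u-1)^p$. Hence $p\le|\alpha(m)|$. ∎

Call the datum *complete* if, for every $m$ and every such $g$, some $f$ has $f_m=\kappa_mg$ and support in $W_0m\cup\{m'\mid |m'|<|m|\}$. By induction on the norm, such elements span $\mathcal A$. In particular $\mathcal A$ is then free over $\mathbb C[\mathfrak t]^{W_0}$.

When $c=1$, the Coulomb branch ring of $(L,V)$ satisfies (1)–(3), by [BFM] and [BFN, §§4–5]. It contains elements with all these leading terms [BFN, §6]. It therefore equals $\mathcal A(R_0,R_1)$.

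### 2.2. Gradings

The ring $\mathcal A(R_0,R_1)$ is graded by the class of $m$ in $\Lambda/\mathbb ZR_0^\vee$, called the *charge*. It is also graded by $\deg\mathfrak t^*=1$ and $\deg\tau^m=\frac12\sum_{R_1}\xi(m)$. The bracket has degree $-1$, and $\kappa_m\tau^m$ has degree
$$\Delta(m)=\tfrac12\sum_{\xi\in R_1}|\xi(m)|-\tfrac12\sum_{\alpha\in R_0}|\alpha(m)|.$$
For a complete datum with $\Delta(m)>0$ for all $m\ne0$, the Hilbert series is given by the monopole formula
$$\sum_{m\in\Lambda/W_0}q^{\Delta(m)}\,\operatorname{Hilb}\big(\mathbb C[\mathfrak t]^{W_{0,m}};q\big).\tag{2.1}$$

### 2.3. Localization

For $\nu\in\mathfrak t$, let $(R_\nu,\Xi_\nu)$ consist of the members of $R_0$ and $\Xi$ vanishing at $\nu$. Let $W_\nu\subset W_0$ be the stabilizer of $\nu$, and $U$ the complement of the remaining hyperplanes.

**Lemma 2.2.** *The rings $\mathcal A(R_0,\Xi)$ and $\mathcal A(R_\nu,\Xi_\nu)$ agree after base change to $U/W_\nu$, which is étale over $\mathfrak t/W_0$. If the first is finitely generated, Poisson and complete, then so is the second.*

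*Proof.* Conditions (1)–(3), without invariance, define equivariant $\mathbb C[\mathfrak t]$-modules for the two data. These agree over $U$. Since $\mathfrak t\times_{\mathfrak t/W_0}U/W_\nu=W_0\times_{W_\nu}U$, taking invariants gives the first claim.

The three properties therefore hold for the second ring near $\nu$. That ring is graded by dilation about $\nu$, so taking homogeneous components gives them globally. ∎

**Lemma 2.3.** *Let $P\subset W$ be the stabilizer of $\nu$, and $\lambda_P$ the projection of $\lambda$ to the span of the coroots of $P$. The germs of $\mathcal M_\lambda$ over $\nu$ are the products of $\mathbb C^{2\dim\mathfrak t^P}$ with the germs over $0$ of the variety $\mathcal M_{\lambda_P}$ formed for $P$.*

*Proof.* By Lemma 2.2 we may intersect $R_0$ and $R_1$ with the root system of $P$. Let $\Lambda_P$ and $\Lambda'$ be the projections of $\Lambda$ to $(\mathfrak t^P)^\perp$ and $\mathfrak t^P$. The former is the coweight lattice of $P$.

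Using the lattice $\Lambda_P\oplus\Lambda'$ gives the product of $\mathcal M_{\lambda_P}$ with the cotangent bundle of a torus. Using $\Lambda$ gives its quotient by the dual of $(\Lambda_P\oplus\Lambda')/\Lambda$. This finite group acts freely on the torus, since $\Lambda'$ surjects onto $(\Lambda_P\oplus\Lambda')/\Lambda$. ∎

The same argument shows that $\mathcal M_\lambda$ has no zero-dimensional leaf unless $R_0\cup R_1$ spans $\mathfrak t^*$.

## 3. Calogero–Moser varieties

### 3.1. Recollections

Let $\mathbf e$ and $\mathbf e_-$ be the trivial and sign idempotents of $W$, and $Z$ the centre of $\mathbf H_c$. Then $Z\cong\mathbf e\mathbf H_c\mathbf e\cong\mathbf e_-\mathbf H_c\mathbf e_-$ and $\mathbf H_c=\operatorname{End}_Z(\mathbf H_c\mathbf e)$. The algebra is Cohen–Macaulay, has global dimension $2r$, and is Azumaya exactly over the smooth locus [EG]. We use four further facts.

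**(Z1)** Leaves correspond to conjugacy classes of pairs $(P,p')$, with $P$ parabolic and $p'\in\mathcal Z_c(P)$ cuspidal. At any point of the leaf, the slice is the germ at $p'$, and the number of simple modules is that at $p'$ [Be, Lo, BG].

**(Z2)** The simple modules at the $\mathbb C^\times$-fixed points are the graded simple quotients of the Verma modules $M(\chi)$. This partitions $\operatorname{Irr}W$ into *families*, one for each fixed point. The point is smooth exactly when its family is a singleton $\{\chi\}$, and then $f_\chi$ divides $D$ up to a power of $z$ [Go].

The Euler element is a bracket of the two quadratic invariants, so it vanishes at cuspidal points. Hence their families lie in $\mathcal E=\{\chi\mid\sum_sc_s\chi(s)=0\}$. The character tables give the following, with unequal parameters in brackets.

| $W$ | $B_2$, $c=1$ | $D_4$ | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
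|---|---|---|---|---|---|---|---|
| $\#\mathcal E$ | 3 | 3 | 4 (2) | 11 (5) | 5 | 2 | 18 |

**(Z3)** A finitely generated graded module $M$ with degrees bounded below has character $\sum a_\chi[M(\chi)]$, with $a_\chi\in\mathbb Z[z^{\pm1}]$. If $N$ is finite-dimensional and graded, with coefficients $b_\chi$, then
$$\langle M,N\rangle:=\sum_i(-1)^i\operatorname{grdim}\operatorname{Ext}^i(M,N)=\sum_\chi a_\chi(z^{-1})b_\chi(z).$$
Indeed, Ext is computed by the Koszul complex $\operatorname{Hom}_W(\wedge^\bullet(\mathfrak t\oplus\mathfrak t^*)\otimes M,N)$. Also, $\operatorname{grdim}\mathbf eM(\chi)=f_\chi/D$.

**(Z4)** Type $A$ has no cuspidal point. Types $B$ and $D$ have one exactly in the cases of Theorem 1.2, and it is unique [BeT].

### 3.2. The trigonometric variety

Let $\widetilde W=\Lambda\rtimes W$, with fundamental alcove $\mathfrak a$ and simple affine roots $a_0,\dots,a_r$. For $w=t_m\bar w$, put $[w]=\tau^m\bar w\in K\rtimes W$. The trigonometric Cherednik algebra $\mathbf H^{\rm tr}$ at $t=0$ is generated by $\mathbb C[\mathfrak t]$, the $[w]$ of length zero, and
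$$s_i=\frac{c_i}{\bar a_i}+\frac{\bar a_i-c_i}{\bar a_i}[s_i],\qquad c_i=c_{\bar a_i}.$$
These satisfy the relations of $\widetilde W$, and $\mathbf H^{\rm tr}=\mathbb C[\mathfrak t]\otimes\mathbb C\widetilde W$ [Ch].

Write $X^m$ for $t_m\in\mathbf H^{\rm tr}$. These elements span $\mathbb C[T^\vee]$. In the Dunkl realization, $\xi\in\mathfrak t^*$ becomes
$$p_\xi+\sum_{\alpha>0}c_\alpha\,\xi(\alpha^\vee)(1-X^{-\alpha^\vee})^{-1}s_\alpha,\tag{3.1}$$
where $p_\xi$ is a momentum coordinate on $T^*T^\vee$. The completion of $\mathbf H^{\rm tr}$ over $s\in T^\vee$ is a matrix algebra over the completed rational Cherednik algebra of the stabilizer $W_s$, compatibly with Poisson brackets [Et, BE].

By (Z1), every point of $\mathcal Z^{\rm tr}=\operatorname{Spec}Z(\mathbf H^{\rm tr})$ therefore has a *type* $P$. This is the Weyl group of a proper subdiagram of the extended Dynkin diagram of $R^\vee$. The slice and the number of simple modules at the point are those of a cuspidal point of $\mathcal Z_c(P)$.

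**Proposition 3.1.** *The centre of $\mathbf H^{\rm tr}$ is $\mathcal A(R,\{\alpha-c_\alpha\}_{\alpha\in R})$, and this datum is complete.*

*Proof.* The centre lies in $K^W$, with the stated bracket. It is isomorphic to $\mathbf e\mathbf H^{\rm tr}\mathbf e$, as one checks on completions. So it equals $\mathbf e\mathbf H^{\rm tr}\cdot1$ for the natural action on $K$.

Conditions (1) and (2) are preserved by each $s_i$, because $[s_i]$ acts trivially on $B_{\bar a_i}/\bar a_iB_{\bar a_i}$.

Consider the coefficient of $[v]$ in an element of $\mathbf H^{\rm tr}$. Its order of vanishing along $\alpha=c_\alpha$ is at least the number of affine roots with linear part $\alpha$ that are positive on $\mathfrak a$ and negative on $v\mathfrak a$. This follows by induction, multiplying on the right by $s_i$. For $v\in t_mW$ and $\alpha>0$, that number is at least $-\alpha(m)$. This gives (3) for positive roots, and $W$-invariance gives it for all roots.

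Finally, let $m$ be dominant and let $w$ be the shortest element of $t_mW$. Up to terms of smaller norm,
$$w\cdot1=\prod_{\alpha(m)<0}\Big(\frac{\alpha-c_\alpha}{\alpha}\Big)^{-\alpha(m)-1}\tau^m.$$
We have $\mathbf e=|W|^{-1}\sum_{v\in W}[v]\prod_{\alpha<0}(\alpha-c_\alpha)/\alpha$. Hence, for $g\in\mathbb C[\mathfrak t]^{W_m}$, the coefficient of $\tau^m$ in $\mathbf e\,g\,w\cdot1$ is $|W_m||W|^{-1}\kappa_mg$. Now apply Lemma 2.1. ∎

*Proof of Theorem 1.1.* A germ of $\mathcal Z_c(W)$ over a point of $\mathfrak t^*$ with stabilizer $P$ occurs in $\mathcal Z^{\rm tr}$ over any $s$ with $W_s=P$. By Lemma 2.2, the germs of $\mathcal Z^{\rm tr}$ over $\lambda$ are the germs of $\mathcal M_\lambda$ over $0$. ∎

Conversely, dilation shows that every germ of $\mathcal M_\lambda$ occurs in $\mathcal Z^{\rm tr}$. In particular $\mathcal M_\lambda$ is normal.

**Lemma 3.2.** *A point of type $W$ lies over some $\lambda$ with $(\lambda,\lambda)=\frac1{12}\sum_{\alpha>0}c_\alpha^2|\alpha^\vee|^2$.*

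*Proof.* The point lies over a central element of $T^\vee$, and we use logarithmic coordinates there. The quadratic invariant of $\mathbb C[\mathfrak t]$ is central, so it equals its coefficient of $1\in W$ in the realization (3.1). This is
$$|p|^2-\sum_{\alpha>0}\frac{c_\alpha^2|\alpha^\vee|^2}{4\sinh^2(\alpha^\vee/2)}.$$
Its rational analogue, with denominators $(\alpha^\vee)^2$, vanishes at the cuspidal point. Now use $1/(4\sinh^2(u/2))=u^{-2}-\frac1{12}+O(u^2)$. ∎

## 4. Conical local models

For $G_2$ and $F_4$ with unequal parameters, we use the automorphism of the Coxeter diagram to arrange $|c_{\rm long}|\le|c_{\rm short}|$. In Bourbaki's notation, consider five cases.

- (a) $G_2$, with $c=1$ and $\lambda=\varpi_2^\vee$.
- (b) $F_4$, with $c=1$ and $\lambda=\varpi_2^\vee$.
- (c) $E_8$, with $c=1$ and $\lambda=\varpi_5^\vee$.
- (d) $F_4$, with unequal parameters and $\lambda=(c_{\rm long},c_{\rm long},2c_{\rm short},0)$.
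- (e) $E_7$, with $c=1$ and $\lambda=\varpi_4^\vee+\varpi_7^\vee$.

In (a), (b), (c) and (e), $V$ is the corresponding space of Theorem 1.2. In (d), since $c_{\rm long}\ne\pm c_{\rm short},\pm2c_{\rm short}$, we have
$$R_0=\{\pm(\varepsilon_1-\varepsilon_2),\pm\varepsilon_4\},\qquad R_1=\{\varepsilon_1\pm\varepsilon_4,\ \varepsilon_2\pm\varepsilon_4,\ \tfrac12(\pm(\varepsilon_1-\varepsilon_2)+\varepsilon_3\pm\varepsilon_4)\}.$$
So this $\mathcal M_\lambda$ does not depend on $c$.

**Lemma 4.1.** *In all five cases, $\Delta(m)>0$ for $m\ne0$. Thus $\mathcal M_\lambda$ is a cone, with vertex $o$. In (a)–(d), $\Delta(m)\ge2$ for $0\ne m\in\mathbb ZR_0^\vee$.*

*Proof.* If $R_0$ vanishes on $m$, use that $R_1$ spans $\mathfrak t^*$. Otherwise take $m$ dominant for $R_0$, and put $m'=m-w_0m$, with $w_0$ the longest element of $W_0$. Then $\sum_{R_1}|\xi(m)|\ge\frac12\sum_{R_1}|\xi(m')|$.

Let $A,B,C$ be the values on $m$ of the highest roots of the factors of $R_0$. In (c), let $A'$ and $B'$ be the values of the roots $\varepsilon_2-\varepsilon_3$ of $A_3$ and $\varepsilon_2-\varepsilon_4$ of $A_4$. Using $|x+y|+|x-y|=2\max(|x|,|y|)$, we obtain:

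| | multiset of values $\xi(m')$ | $\sum_{R_0}\lvert\alpha(m)\rvert$ | lower bound for $\Delta(m)$ |
|---|---|---|---|
| (a) | $\{\pm A,\pm3A\}$ | $2A$ | $A$ |
| (b) | $\{\pm A\}+\{0,0,\pm B,\pm2B\}$ | $2A+4B$ | $\max(A,B)$ |
| (c) | $\{\pm A,\pm A'\}+\{0,0,\pm B,\pm B',\pm B\pm B'\}$ | $6A+2A'+8B+4B'$ | $\max(A,B)$ |
| (d) | $\{\pm A\}+\{\pm B,\pm2B\}$ | $2A+2B$ | $\max(A-B,B)$ |
| (e) | $(\{\pm A\}+\{0,\pm B\}+\{0,\pm C\})\cup\{0,\pm C\}$ | $2A+4B+4C$ | $\frac12(C+\max(A,\lvert B-C\rvert))$ |

For example, in (c) the terms involving $A'$ contribute at least $2A'+6B+2B'$ to $\frac12\sum|\xi(m')|$. Those involving $A$ contribute at least $6A+2B+2B'+2\max(A,B)$.

For $0\ne m\in\mathbb ZR_0^\vee$, some highest root takes a value at least $2$. In (d), both $A$ and $B$ are moreover even. ∎

**Lemma 4.2.** *In (a)–(d), the torus defined by the charge is a maximal torus of the group of Poisson automorphisms of the germ at $o$. Its dimension is $1,1,1,2$ respectively.*

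*Proof.* The automorphisms rescaling the bracket form an extension of an algebraic group by a pro-unipotent group, so its maximal tori are conjugate. Choose one containing both grading tori. It commutes with the contracting action, so it acts on $\mathcal M_\lambda$.

A Poisson vector field $v$ from this torus has Hamiltonian $\omega(\mathrm{eu},v)$, up to sign, where $\mathrm{eu}$ generates the contracting action. This function is regular by normality, and has degree $1$ and charge $0$. By Lemma 4.1, all such functions lie in $(\mathfrak t^*)^{W_0}$, whose dimension is that of the charge torus. ∎

## 5. Discrete series

In this section $c=1$, and $\lambda$ is as in (a), (b), (c) or (e). Then $2\lambda$ is the weighted Dynkin diagram of a distinguished nilpotent element $e$.

### 5.1. Graded Hecke algebras

For a vertex $x$ of $\mathfrak a$, let $W_x\subset\widetilde W$ be generated by the reflections fixing $x$, and let $G_x$ be the corresponding pseudo-Levi subgroup. The subalgebra $\mathbb H_x=\mathbb C[\mathfrak t]\otimes\mathbb CW_x$ is the graded Hecke algebra of $G_x$. We use one vertex from each $\widetilde W$-orbit whose full stabilizer is $W_x$. Outside (e), this means all vertices.

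Call a simple $\mathbb H_x$-module *discrete* if its weights are strictly positive combinations of the simple coroots. These are the Iwahori–Matsumoto duals of the discrete series. We recall two facts.

**(H1)** Discrete modules correspond to $G_x$-classes of pairs $(e',\rho)$. Here $e'\in\mathfrak g_x$ is distinguished, and $\rho$ is an irreducible representation of its component group occurring in the cohomology of its Springer fibre. The central character is half the weighted Dynkin diagram of $e'$. The weight multiplicities are the multiplicities of $\rho$ in the cohomology of the corresponding pieces of the fixed locus of the Springer fibre. Modulo properly induced modules, the Grothendieck group is spanned by duals of tempered modules, whose real central characters are halves of weighted Dynkin diagrams [KL, Lu].

**(H2)** The Euler–Poincaré pairing $EP$ of finite-dimensional $\mathbb H_x$-modules vanishes on properly induced modules. Discrete modules are orthonormal for it [OS, Chan].

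Let $\Pi$ be the set of discrete modules of the algebras $\mathbb H_x$ with weights in $W\lambda$. The orbits $e'$ conjugate to $e$ are listed in [So]. The Springer correspondence [Ca, §13.3] gives the number of $\rho$, shown in square brackets when it exceeds one.

| $e$ | orbits $e'$ | $\#\Pi$ |
|---|---|---|
| $G_2(a_1)$ | $G_2(a_1)$ [2], $A_1+\tilde A_1$, $A_2$ | 4 |
| $F_4(a_3)$ | $F_4(a_3)$ [4], $B_4(a_2)$ [3], $C_3(a_1)+A_1$ [2], $A_2+\tilde A_2$, $A_3+\tilde A_1$ | 11 |
| $E_7(a_5)$ | $E_7(a_5)$ [3], $D_6(a_2)+A_1$, $A_5+A_2$ | 5 |
| $E_8(a_7)$ | $E_8(a_7)$ [6], $E_7(a_5)+A_1$ [3], $D_8(a_5)$ [3], $E_6(a_3)+A_2$ [2], $D_5(a_1)+A_3$, $2A_4$, $A_5+A_2+A_1$ | 17 |

### 5.2. Induced modules

Let $\widehat{\mathbf H}$ be the base change of $\mathbf H^{\rm tr}$ to the completion of $\mathbb C[\mathfrak t]^W$ at $\lambda$. It contains weight idempotents $1_\mu$, for $\mu\in W\lambda$.

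Give $g\,1_\mu[w]$ degree $-(\mu,w(0))$, for any function $g$. This is multiplicative, and the generators $1_\mu s_i1_{\mu'}$ are homogeneous. So $\widehat{\mathbf H}$ is graded. On the centre, this is the charge grading composed with $m\mapsto-(\lambda,m)$.

The space $1_\mu\widehat{\mathbb H}_x1_{\mu'}$ has degree $(\mu'-\mu,x)$. Hence any graded $\widehat{\mathbb H}_x$-module $N$ is a direct sum of submodules $N^{(d)}$, where $1_\mu N^{(d)}$ has degree $d-(\mu,x)$. Grade $\pi\in\Pi$ by $\pi=\pi^{(0)}$, and put
$$I(\pi)=\widehat{\mathbf H}\otimes_{\widehat{\mathbb H}_x}\pi.$$

For $w$ shortest in $wW_x$, the weight space $\pi_\mu$ contributes to $I(\pi)$ a space of weight $\bar w\mu$ and degree
$$-(\bar w\mu,wx)=(\mu,w^{-1}(0)-x).\tag{5.1}$$
The vector $w^{-1}(0)-x$ is dominant for $G_x$. Since $\pi$ is discrete, the degrees of $I(\pi)$ are bounded below, and its graded pieces are finite-dimensional.

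**Proposition 5.1.** *We have $\langle I(\pi),I(\pi')\rangle=\delta_{\pi\pi'}$. Each $I(\pi)$ has a descending graded filtration, with degrees tending to infinity, whose quotients are finite-dimensional and supported at $o$. Consequently there are at least $\#\Pi$ simple modules at $o$.*

*Proof.* Frobenius reciprocity gives
$$\langle I(\pi),N\rangle=\sum_dEP(\pi,N^{(d)})z^d.\tag{5.2}$$
Let $\pi'$ belong to the vertex $x'$. The Mackey filtration of $I(\pi')$ is graded. Its quotient for the double coset $W_xwW_{x'}$ is induced from the parabolic subalgebra of $\mathbb H_x$ for $W_x\cap wW_{x'}w^{-1}$. This subalgebra is proper unless $wx'=x$, which forces $x'=x$ and $w\in W_x$. Now (H2) gives orthonormality.

The module $I=I(\pi)$ is supported on the fibre over $\lambda$, which has dimension $r$ by flatness. It is free of finite rank over $\mathbb C[T^\vee]$, so its support has pure dimension $r$. The support is therefore a union of components of the fibre. In particular it is stable under the contracting action.

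Let $J$ be the ideal of the fibre generated by the functions of positive degree for the grading of $\widehat{\mathbf H}$. Then $I/JI$ is finitely generated over a nonpositively graded ring, so it is finite-dimensional. Its support is finite and stable under contraction, so it is $\{o\}$. The submodules $J^iI$ give the required filtration.

Choose gradings on the simple modules $N_j$ that occur as composition factors. Then
$$\delta_{\pi\pi'}=\sum_j\langle I(\pi),N_j\rangle\,[I(\pi'):N_j]_z$$
in a field of Laurent series. Comparing ranks gives the last claim. ∎

## 6. Slices to symplectic leaves

### 6.1. Proof of Theorem 1.2

*Classical types.* Type $B$ is [BMS, §9], which also treats $m=0$. For that parameter, $\mathcal Z_c(B_n)=\mathcal Z_c(D_n)/\mathbb Z_2$. The unique cuspidal point of $D_{j^2}$ is fixed by the involution, and its image is cuspidal. So its germ is a normal connected double cover of $\overline{\mathcal O(j,2j)}$, unramified in codimension one. This cover is unique, since $\pi_1(\mathcal O(j,2j))=\mathbb Z/2$.

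*Types $G_2,F_4,E_6,E_8$, with $c=1$.* Let $P$ be the type of the vertex $o$. By Proposition 5.1, there are at least $4,11,17,5$ simple modules at $o$ in cases (a), (b), (c), (e) respectively. By (Z4), the possible nontrivial types are:

- $G_2$ in (a);
- $B_2,F_4$ in (b);
- $D_4,E_6,E_7,E_8$ in (c);
- $D_4,E_6,E_7$ in (e).

The table in (Z2) forces $P=G_2,F_4,E_8,E_6$ respectively. In each case at most one character of $\mathcal E$ remains. A second cuspidal point would need two.

*Type $G_2$, unequal parameters.* Choose orthogonal roots $\alpha$ short and $\beta$ long. Take $\alpha(\lambda)=c_{\rm short}$ and $\beta(\lambda)=c_{\rm long}$. Since $c_{\rm long}\ne\pm c_{\rm short},\pm3c_{\rm short}$, we have $R_0=\emptyset$ and $R_1=\{\alpha,\beta\}$.

In the coordinates $\alpha,\beta$, the lattice $\Lambda$ consists of integer pairs with even sum. So $\mathcal A$ is the even part of $\mathbb C[\tau_1,\alpha\tau_1^{-1},\tau_2,\beta\tau_2^{-1}]$, and $\mathcal M_\lambda=\mathbb C^4/\pm1$. Its vertex has type $G_2$. Uniqueness follows from $\#\mathcal E=2$.

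*Type $F_4$, unequal parameters.* In (d), $\deg\tau^m=m_1+m_2+m_3$ is an integer. Since the bracket has degree $-1$, the vertex is a leaf. Its type is therefore $F_4$ or $B_4$. In the second case the germ would be $\overline{\mathcal O(1,5)}$, which has a four-dimensional Poisson torus. This contradicts Lemma 4.2. Uniqueness of the cuspidal point is proved in [BoT].

Choose an irrational ratio of parameters. By (Z4), no nontrivial type of smaller rank then occurs in $\mathcal M_\lambda$. So the singularity is isolated.

*Type $E_7$.* Here $\mathcal E=\{\chi,\chi'\}$, with $\chi'=\chi\otimes\mathrm{sgn}$ of dimension $512$. Put $F(z)=\prod_h(1-z^h)$, where $h$ runs over $1,1,3,3,5,7,9$. The tables in [Ca, §13.9] give
$$f_\chi\pm f_{\chi'}=z^{11}D(z)/F(\pm z).\tag{6.1}$$
The polynomials $F(z)$ and $F(-z)$ are coprime, so their nonconstant sum does not divide their product. Thus $z^{-11}f_\chi$ does not divide $D$. The Euler element separates $\mathcal E$ from all other characters, so (Z2) shows that $\mathcal E$ is one family.

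Let $\mathsf Z\subset\mathsf H$ be the completions of $Z\subset\mathbf H_c$ at its point. The projectives $\mathsf H\mathbf e$ and $\mathsf H\mathbf e_-$ are indecomposable. If they were isomorphic, we would have $f_{\chi'}=z^af_\chi$ and $f_\chi=z^af_{\chi'}$ for some $a$, contradicting (6.1). So $\mathsf H$ is Morita equivalent to $\operatorname{End}_{\mathsf Z}(\mathsf Z\oplus\mathcal D)$, where $\mathcal D=\mathbf e\mathsf H\mathbf e_-$ is a nonfree reflexive module of rank one.

Let $N$ be the simple quotient of $\mathsf H\mathbf e$, and write $[N]=a[M(\chi)]+a'[M(\chi')]$. Then $\dim\mathbf eN=1$ and $\mathbf e_-N=0$. After a grading shift, (6.1) gives $a\pm a'=F(\pm z)$. By (Z3), the ungraded Euler pairing of $N$ with itself is $2^{13}$.

Hence a projective resolution of $N$ has class $2^{13}([\mathsf H\mathbf e]-[\mathsf H\mathbf e_-])$. Applying $\mathbf e$ and taking determinants shows that $\mathcal D$ has finite order in the class group. The associated cyclic cover has canonical singularities, so all reflexive powers $\mathcal D^{(i)}$ are Cohen–Macaulay.

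By the Auslander–Buchsbaum formula, $\operatorname{Hom}(\mathsf Z\oplus\mathcal D,\mathcal D^{(2)})$ is projective over $\operatorname{End}(\mathsf Z\oplus\mathcal D)$. So $\mathcal D^{(2)}$ is $\mathsf Z$ or $\mathcal D$, and hence is $\mathsf Z$. The double cover $\widetilde{\mathsf Z}=\mathsf Z\oplus\mathcal D$ satisfies $\operatorname{End}_{\mathsf Z}(\widetilde{\mathsf Z})=\widetilde{\mathsf Z}\rtimes\langle\sigma\rangle$, with $\sigma$ the covering involution. This algebra has finite global dimension, so $\widetilde{\mathsf Z}$ is regular. Finally, the Koszul resolution gives $\frac12\det(1-\sigma)=2^{13}$, so $\sigma=-1$. ∎

### 6.2. Proof of Theorem 1.3

The leaves and slices are given by (Z1) and Theorem 1.2. Distinct leaves have distinct dimensions. So $\mathfrak L_P\subset\overline{\mathfrak L_Q}$ exactly when $S(P)$ has a leaf of codimension $2\operatorname{rk}Q$.

In classical types this follows from the orbit stratification of $\overline{\mathcal O(j,2j+m)}$, whose slices are the $\overline{\mathcal O(i,2i+m)}$. The singularities $S(E_7)$, and $S(F_4)$ with unequal parameters, are isolated. By transitivity, four pairs $(Q,P)$ remain.

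For $B_2$ and $D_4$ with $c=1$, Lemma 3.2 gives $(\lambda,\lambda)=1$ and $2$ respectively, in standard coordinates. Also $R_0\cup R_1$ spans. This forces $\lambda$ to be conjugate to $(1,0)$ for $B_2$, and to a coroot for $D_4$. For the latter, note that four independent roots either generate the root lattice or are orthogonal. These vectors are restrictions of the $\lambda$ in (b) and (e) respectively. Lemma 2.3 gives the relations for $(B_2,F_4)$ and $(D_4,E_6)$.

The entry $E_7(a_5)+A_1$ in Section 5 shows that the $\lambda$ in (c) restricts to that in (e) on a parabolic subsystem $E_7$. This gives $(E_6,E_8)$.

Finally, suppose that the cone in (c) has a two-dimensional leaf. Its image in $\mathfrak t/W_0$ is a curve [We, Lemma 3.2]. By Lemma 2.3, $\mathcal M_{\lambda_P}$ then has a zero-dimensional leaf for some $P$ of rank $7$. By (Z4), both $P$ and the type of this leaf are $E_7$. Lemma 3.2 gives $(\lambda_P,\lambda_P)=21/2$. But $\lambda_P$ is a coweight of $E_7$, so its squared norm is $0$ or $3/2$ modulo $2$. This is a contradiction. ∎

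## 7. Cubic, quartic and quintic rings

We now consider (a), (b) and (c). Scale the inner product so that $(\lambda,-)=\sum_{R_1}\alpha$. This character is twice a fundamental weight, and is the character of the discriminant on $V$.

Take $e$ in the open orbit of $V$. Its stabilizer in $L$ is $\mathfrak S_n$, which is also its reductive centralizer in $G$. Let $\gamma\in\mathfrak S_n$. After conjugating in $L$, write $\gamma=\exp(2\pi i\eta)$ with $\eta\in\mathbb Q\Lambda$. The vector $v=t^{-\eta}e\in V((t))$ corresponds to the algebra $E_\gamma$ [WY]. By the parameterization of rings over a principal ideal domain [Bh, BSW],
$$X_{\gamma,d}=\{g\in L((t))/L[[t]]\mid g^{-1}v\in V[[t]],\ \operatorname{val}\operatorname{disc}(g^{-1}v)=d\}.$$
These are generalized affine Springer fibres, as in [HKW]. They are projective, because the orbit map of $e$ under the derived group of $L$ is finite.

Since $e$ is distinguished, $\gamma$ is conjugate to $\exp(2\pi ix)$ for a unique vertex $x$. So (H1) identifies $\Pi$ with a set of classes of pairs $(\gamma,\rho)$. Write $\pi_{\gamma,\rho}$ for the corresponding module, and set it to zero for the other pairs.

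**Lemma 7.1.** *We have $\zeta_{\gamma,\rho}=\operatorname{grdim}\mathbf eI(\pi_{\gamma,\rho})$. Moreover,*
$$\zeta_{\gamma,\rho}(z^{-1})=(-1)^rz^{\dim V}\zeta_{\gamma,\rho}(z).$$

*Proof.* Let $L_\gamma$ be the centralizer of $\gamma$ in $L$. It is connected, with Weyl group $W_\gamma$. For $y\in\eta+\Lambda$, let $V_y$ be the sum of the $\mathfrak g_\alpha\subset V^\gamma$ with $\alpha(y)\le0$. Choose a Borel subgroup $B\subset L_\gamma$ whose roots are nonpositive on $y$. Let $h(y)$ be the multiplicity of $\rho$ in the Euler characteristic of $\{gB\mid g^{-1}e\in V_y\}$. We show that both series equal
$$\frac1{|W_\gamma|}\sum_{y\in\eta+\Lambda}h(y)\,z^{-(\lambda,y)}.\tag{7.1}$$

Loop rotation twisted by $\eta$ fixes $v$ and commutes with $Z(\gamma)$. Its fixed components in the affine Grassmannian are the partial flag varieties $\{t^{-\eta}gt^y\mid g\in L_\gamma\}$, for $y\in(\eta+\Lambda)/W_\gamma$. Such a point lies in $X_{\gamma,d}$ exactly when $g^{-1}e\in V_y$ and $d=-(\lambda,y)$. Passing to full flags multiplies the equivariant Euler characteristic by the order of the stabilizer of $y$. This gives (7.1) for $\zeta_{\gamma,\rho}$.

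On the algebraic side, $\lambda$ is dominant, so the formula for $\mathbf e$ shows that $\mathbf e1_\lambda\mathbf e$ is a unit multiple of $\mathbf e$. Also $1_\lambda\widehat{\mathbb H}_01_\lambda$ is the nil-Hecke ring of $W_0$, a matrix algebra of size $|W_0|$. Hence $\operatorname{grdim}1_\lambda I=|W_0|\operatorname{grdim}\mathbf eI$.

In (5.1), take $\bar w\mu=\lambda$ and put $y=wx$. Then $y$ runs over $W_0(\eta+\Lambda)$. The element $\bar w$ carries the positive roots of $G_x$ to the roots $\alpha$ for which $\alpha-\alpha(y)$ is a positive affine root. For $\alpha\in R_1$ this means $\alpha(y)\le0$. So $\dim\pi_\mu=h(y)$ by (H1), and we obtain (7.1) again.

Fix $\epsilon\in\mathfrak a$. The number $h(y)$ depends only on the Weyl chamber of $Z_G(\gamma)$ containing $\epsilon-y$. Apply Stanley reciprocity to each chamber. This contributes $(-1)^r$, replaces $\eta$ by $-\eta$, and replaces $\alpha(y)\le0$ by $\alpha(y)\le-1$. Translating $y$ by $\lambda$ gives
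$$\zeta_{\gamma,\rho}(z^{-1})=(-1)^rz^{\dim V}\zeta_{\gamma^{-1},\rho}(z).$$
These series vanish unless $\rho(\gamma)=1$. In that case $(\gamma^{-1},\rho)$ and $(\gamma,\rho)$ are conjugate in $\mathfrak S_n$, for $n\le5$. ∎

*Proof of Theorem 1.4.* Let $\mathsf H$ be the completion of $\widehat{\mathbf H}$ at $o$. By Section 6, it is the completion of $\mathbf H_c$ at the cuspidal point. It therefore carries two $\mathbb C^\times$-actions: the one from Section 5 and the usual one. On the centre, both are Poisson with kernel $\{\pm1\}$.

*Comparing the gradings.* Consider the automorphisms of $\mathsf H$ that are Poisson on the centre. By conjugacy of maximal tori, we may conjugate one action, within the identity component, so that the two commute. By Lemma 4.2, they are then equal or inverse on the centre. The $SL_2$-action on $\mathbf H_c$ conjugates the usual action to its inverse, so we may assume that they are equal there.

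Their difference is generated by a derivation that is linear over the centre. Over the Azumaya locus it is $\operatorname{ad}u$ for a unique $u$ of trace zero, and reflexivity gives $u\in\mathsf H$. This element is invariant under both actions, and is semisimple with rational eigenvalues. Adding $u$ and a constant to grading operators therefore identifies the two categories of graded modules. The indecomposable projective $\mathsf H\mathbf e$ is preserved up to shift.

*The injection.* By Proposition 5.1, $I(\pi)$ now defines a module as in (Z3), with coefficients $a_{\pi\chi}$ supported on the cuspidal family. Apply (Z3) to the finite-dimensional quotients of $I(\pi')$ and pass to the limit. We get
$$\sum_\chi a_{\pi\chi}(z^{-1})\,a_{\pi'\chi}(z)=\delta_{\pi\pi'}.$$
For $\pi=\pi'$, the constant term is the sum of the squares of all coefficients. Hence $[I(\pi)]=z^k[M(\chi)]$ for a single $\chi$, and the map $\pi\mapsto\chi$ is injective. By Lemma 7.1, $f_\chi=z^aD\,\zeta_{\gamma,\rho}$ for some $a$.

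*The shift.* By Lemma 7.1, $f_\chi$ is palindromic with mean exponent $a+\frac12(|R^+|+r-\dim V)$. The mean exponent of any fake degree is $\frac12\sum_s(1-\chi(s)/\chi(1))$, summed over reflections. Here this is $\frac12|R^+|$, since $\chi\in\mathcal E$. So $a=\frac12(\dim V-r)=b$.

*Surjectivity.* Suppose that some $\chi$ in the family is missed. Let $N$ be its baby Verma module, of class $D\cdot[M(\chi)]$. Then $\langle I(\pi),N\rangle=0$ for all $\pi\in\Pi$.

Any nilpotent element of $\mathfrak g_x$ with weighted Dynkin diagram in $2W\lambda$ is conjugate to $e$, and so is distinguished. By (H1), (H2) and (5.2), each $\mathbb H_x$-module $N^{(d)}$ therefore lies in the radical of $EP$.

The cellular chain complex of the alcove decomposition resolves $N$ by the modules $\widehat{\mathbf H}\otimes_{\widehat{\mathbb H}_F}N$, where $F$ runs over the faces of $\mathfrak a$. We have just seen that vertices contribute zero to $\langle N,N\rangle$. The other faces also contribute zero, since $\mathbb H_F$ has a polynomial tensor factor in degree zero. But (Z3) gives $\langle N,N\rangle=D(z)D(z^{-1})\ne0$. This is a contradiction. ∎

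For $G_2$ and $F_4$ the family is $\mathcal E$, which is Lusztig's cuspidal family. For $E_8$ it contains $4480_y$, from the pair $(1,1)$, and the other sixteen members of Lusztig's family by [Ci].

**Example 7.2.** Let $\gamma$ be a $3$-cycle in $\mathfrak S_3$. The orders in $\mathbb C((t^{1/3}))$ fixed by loop rotation correspond to numerical semigroups containing $3$. There are $\lfloor g/3\rfloor+1$ of genus $g$, and each has $d=2g+2$. So
$$\zeta_{\gamma,1}=\frac{z^2}{(1-z^2)(1-z^6)}.$$
Theorem 1.4 gives $f_\chi=z^3$, the fake degree of the two linear characters in the cuspidal family of $G_2$.
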